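\documentclass[11pt]{article}
\usepackage[T1]{fontenc}
\usepackage{lmodern}
\usepackage[a4paper,margin=2.3cm]{geometry}
\usepackage{amsmath,amssymb,amsthm}
\usepackage{parskip}
\usepackage{enumitem}
\usepackage[hidelinks]{hyperref}

\newcommand{\F}{\mathbb F}
\newcommand{\A}{\mathbb A}
\newcommand{\PP}{\mathbb P}
\newcommand{\Ql}{\overline{\mathbb Q}_\ell}
\newcommand{\1}{\mathbf 1}
\newcommand{\cH}{\mathcal H}
\newcommand{\cL}{\mathcal L}
\newcommand{\cS}{\mathcal S}
\newcommand{\cG}{\mathcal G}
\newcommand{\cO}{\mathcal O}
\newcommand{\supp}{\operatorname{supp}}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{conjecture}[theorem]{Conjecture}

\title{Sharp $L^2$ extension theorem for hypersurfaces in $\F_q^d$}
\author{Claude}
\date{Autonomous unpublished manuscript}

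\begin{document}
\maketitle

\begin{abstract}
Let $S\subseteq\F_q^d$ be a hypersurface of degree $e$ with $|S|\asymp q^{d-1}$, and let $s(S)$ be the smallest support size of a nonzero function with spectrum in $S$. We prove that $R_S^*(2\to r)\asymp_{e,r}1+q^{1/2}s(S)^{1/r-1/2}$ for every $r>2$, with no assumption on curvature, singularities, or the characteristic. If $d=2m$, $e\ge2$, and the projective closure of $S$ is smooth and transverse to the hyperplane at infinity, we obtain the explicit bound $R_S^*(2\to 2+2/m)^2\le eq^{d-1}/|S|$. This extends the sharp spherical theorem of Pham and Xue to all degrees and all characteristics. The proofs rest on a spectral gap for the Fourier transform between two arbitrary hypersurfaces, which we derive from the hard Lefschetz theorem.
\end{abstract}

\tableofcontents

\section{Introduction}
\subsection{Background and main results}

Fix a prime power $q$ and a nontrivial additive character $\psi$ of $\F_q$, and put $V=\F_q^d$. A polynomial $Q\in\F_q[\xi_1,\dots,\xi_d]$ of degree $e\ge1$ defines the hypersurface
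\[
 S=\{\xi\in V:Q(\xi)=0\},
\]
which we assume to be nonempty. We give $S$ the uniform probability measure $d\sigma$ and give $V$ counting measure. The extension of $f:S\to\mathbb C$ is
\[
 (f\,d\sigma)^\vee(x)=\frac1{|S|}\sum_{\xi\in S}f(\xi)\psi(x\cdot\xi),
\]
and $R_S^*(2\to r)$ is the norm of this operator from $L^2(S,d\sigma)$ to $L^r(V)$.

The problem of bounding such norms uniformly in $q$ is due to Mockenhaupt and Tao~\cite{MT}. Optimal Fourier decay gives the Stein--Tomas range $r\ge2+4/(d-1)$; for spheres this was shown by Iosevich and Koh~\cite{IK}. In even dimensions more is true. Iosevich, Koh and Lewko~\cite{IKL} reached the sharp exponent $2+4/d$ for the paraboloid in even dimensions $d\ge8$. The work closest to ours is that of Pham and Xue~\cite{PX}, who proved
\begin{equation}\label{eq:PX}
 R_S^*(2\to r)\lesssim_m1,\qquad r\ge 2+\frac2m,
\end{equation}
when $q$ is odd and $S$ is a nonzero level set of a nondegenerate quadratic form on $\F_q^{2m}$. See also~\cite{PX2} for sharp $L^4$ estimates in odd dimensions. These improvements depend on the equation of $S$ being quadratic.

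We treat arbitrary hypersurfaces. Define
\[
 s(S)=\min\bigl\{|\supp(f\,d\sigma)^\vee|:f\ne0\bigr\}.
\]
If $S$ contains an affine subspace of dimension $k$, then $s(S)\le q^{d-k}$. It is well known that an extension estimate gives a lower bound for $s(S)$, that is, a support uncertainty principle; see~\cite{IM} and~\cite[Section~4]{PX2}. Our main result is the converse: the single integer $s(S)$ determines all the $L^2$ extension norms.

\begin{theorem}\label{thm:main}
For $2<r\le\infty$ there is a constant $C_r$, depending only on $r$, such that every hypersurface $S\subseteq\F_q^d$ of degree $e$ satisfies
\[
 \max\Bigl\{1,\Bigl(\frac{q^d}{|S|}\Bigr)^{1/2}s(S)^{\frac1r-\frac12}\Bigr\}
 \le R_S^*(2\to r)\le
 C_r\Bigl(\frac{eq^{d-1}}{|S|}\Bigr)^{1/2}\Bigl(1+q^{1/2}s(S)^{\frac1r-\frac12}\Bigr).
\]
In particular, if $e$ is bounded and $|S|\gtrsim q^{d-1}$, then
\[
 R_S^*(2\to r)\lesssim1\quad\Longleftrightarrow\quad s(S)\gtrsim q^{r/(r-2)}.
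\]
\end{theorem}

Let $\cS\subset\A^d$ be the scheme $Q=0$ over $\overline{\F}_q$. Let $\overline\cS\subset\PP^d$ be its closure, and let $\cS_\infty$ be the intersection of $\overline\cS$ with the hyperplane at infinity. We call $S$ \emph{regular} if $d,e\ge2$ and both $\overline\cS$ and $\cS_\infty$ are smooth. For regular hypersurfaces the exponent and the constant are explicit.

\begin{theorem}\label{thm:regular}
Let $S$ be regular, and put $m=\lfloor d/2\rfloor$. Then $s(S)\ge(q/e)^{m+1}$ and
\[
 R_S^*(2\to r)\le\Bigl(\frac{eq^{d-1}}{|S|}\Bigr)^{1/2},\qquad r\ge2+\frac2m.
\]
\end{theorem}

The right side is $\sqrt e+O_{d,e}(q^{-1/2})$ by the Lang--Weil estimate~\cite{LW}. For odd $d$ the exponent is that of Stein and Tomas, and for even $d$ it is $2+4/d$. The range is sharp in every degree. Indeed, the hypersurface $\sum_i(-1)^{i+1}\xi_i^e=1$ is regular when $e$ is prime to $q$, and it contains an affine subspace of dimension $d-m-1$.

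\begin{corollary}\label{cor:spheres}
Let $Q_0$ be a form of degree $e\ge2$ in $2m$ variables whose gradient has no zero in $\overline{\F}_q^{\,2m}\setminus\{0\}$. Then \eqref{eq:PX} holds for $S_j=\{Q_0=j\}$, $j\ne0$, in every characteristic, with a constant depending only on $m$ and $e$. If $e=2$, then
\[
 R_{S_j}^*(2\to r)\le\Bigl(\frac2{1-q^{-m}}\Bigr)^{1/2},\qquad r\ge2+\frac2m .
\]
\end{corollary}

Theorem~\ref{thm:main} also allows us to pass to singular hypersurfaces.

\begin{corollary}\label{cor:singular}
Let $e\ge2$, and let $\delta\ge-1$ be the larger of the dimensions of the singular loci of $\overline\cS$ and $\cS_\infty$. If $n=d-1-\delta\ge2$, then $R_S^*(2\to r)\lesssim_{d,e}1$ for $r\ge2+2/\lfloor n/2\rfloor$.
\end{corollary}

Cylinders over the example above, in $n$ variables, show that this range is sharp for each pair $(d,\delta)$. On algebraic sets we obtain a stronger estimate, in which the degree of the equations replaces the cardinality.

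\begin{theorem}\label{thm:trace}
Let $S$ be regular. Let $B\subset\A^d$ be an algebraic set of dimension at most $d/2$, cut out over $\overline{\F}_q$ by polynomials of degree at most $D$. Then
\[
 \sum_{x\in B\cap V}|(f\,d\sigma)^\vee(x)|^2\le\frac{eq^{d-1}}{|S|}\,D\,\|f\|_{L^2(S,d\sigma)}^2 .
\]
\end{theorem}

For comparison, on a sphere in dimension $2m$, the bound of~\cite[Theorem~7.1]{PX} for a general set of $q^m$ points has the factor $q^{1/2}$ in place of $D$.

The results above come from weighted versions of the following spectral gap. Let $\Pi$ be the orthogonal projection of $L^2(V)$ onto the functions with spectrum in $S$.

\begin{theorem}\label{thm:gap}
Let $S$ be any hypersurface of degree $e$, and let $Z\subseteq V$ be the zero set of any nonzero polynomial of degree $D$ over $\overline{\F}_q$. Every eigenvalue of $\Pi\1_Z\Pi$ is either equal to $1$ or at most $eD/q$.
\end{theorem}

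When $Z$ is a hyperplane, this says that a line either lies in $S$ or meets it in at most $e$ points. When $Z=S=\{x_1\cdots x_d=1\}$, the threshold $eD/q$ corresponds exactly to Deligne's bound $dq^{(d-1)/2}$ for Kloosterman sums.

\subsection{Main ideas}

Let $P$ be a polynomial of degree $D$ that vanishes to order at least $w(a)$ at each $a\in V$. We bound an eigenvalue $\lambda$ of $\Pi w\Pi$ by a positivity argument, in the spirit of Weil's proof of the Riemann hypothesis for curves~\cite{Weil}.

\paragraph{Eigenfunctions as cohomology classes.}
We pull back the $\ell$-adic Fourier transform of $\cS$ by the Lang map $x\mapsto x^q-x$, and blow up the points of $V$. A function $u$ with spectrum in $S$ then defines a cohomology class $\alpha$. The hyperplane class acts on $\alpha$ like the scalar $e/q$, and the exceptional divisor over $a$ acts like multiplication by $\1_{\{a\}}$. Thus, if $u$ is an eigenfunction, the effective divisor defined by $P$ acts like the scalar $eD/q-\lambda$.

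\paragraph{Positivity from the hard Lefschetz theorem.}
We show that this scalar is nonnegative when $\alpha$ is primitive on the divisor. In characteristic zero such statements belong to the Hodge--Riemann relations (compare~\cite{dCM}), whose analogue in positive characteristic is Grothendieck's standard conjecture of Hodge type~\cite{Gro}. We prove the case we need directly. A wrong sign is amplified on a high fiber power of a pencil, until an ample class annihilates a tensor power of $\alpha$. This contradicts the hard Lefschetz theorem. The amplification is a form of the tensor power trick of Rankin and Deligne~\cite{WeilI}.

\paragraph{Two sources of primitivity.}
The class $\alpha$ is primitive if $u$ is orthogonal to all functions with spectrum in $S$ and support in $\{P=0\}$. This gives Theorem~\ref{thm:gap}. For Theorem~\ref{thm:main} we construct $P$ with fewer than $s(S)$ rational zeros, by the polynomial method with multiplicities~\cite{Dvir,DKSS}. For regular $S$, the obstruction to primitivity lies in $H_c^{d+1}$ of the base locus of the available polynomials. It vanishes when this locus has dimension at most $d/2$, which explains the gain in even dimensions.

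Section~\ref{sec:prelim} collects the tools. The positivity theorem is proved in Section~\ref{sec:positivity} and the spectral gap in Section~\ref{sec:gap}. Theorem~\ref{thm:main} follows in Section~\ref{sec:main}, and the results on regular hypersurfaces in Section~\ref{sec:regular}. Section~\ref{sec:conj} formulates the remaining problem.

\subsection*{Scope of the results}

All estimates have source exponent two, and all characteristics are allowed. Theorem~\ref{thm:main} expresses the extension norm of every hypersurface through $s(S)$. We do not prove that $s(S)$ is always governed by the affine subspaces contained in $S$; this is Conjecture~\ref{conj}.

\section{Fourier and cohomological preliminaries}\label{sec:prelim}

\subsection{Fourier conventions}

Put $\psi_b(x)=\psi(b\cdot x)$, and let $\cH$ be the span of the $\psi_b$ with $b\in S$. This is the range of $\Pi$. Extension maps $L^2(S,d\sigma)$ onto $\cH$ and multiplies $L^2$ norms by $(q^d/|S|)^{1/2}$. With $\kappa=r/(r-2)$, the exponent conjugate to $r/2$, duality gives
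\begin{equation}\label{eq:dual}
 R_S^*(2\to r)^2=\frac{q^d}{|S|}\sup\bigl\{\|\Pi w\Pi\|:w\ge0,\ \|w\|_{L^\kappa(V)}=1\bigr\}.
\end{equation}

The matrix of $\Pi$ is $q^{-d}\sum_{b\in S}\psi_b(x-y)$. If $w$ is integer valued, the eigenvalues of $\Pi w\Pi$ are therefore algebraic. An automorphism $\iota$ of $\mathbb C$ turns the projection defined by $\psi$ into the one defined by $\iota\circ\psi$. Hence it turns an identity $\Pi(wu)=\lambda u$ or $u=\Pi v$ into the same identity for the character $\iota\circ\psi$ and the conjugated data.

\subsection{Perverse sheaves}

We work over $\Bbbk=\overline{\F}_q$ with bounded constructible complexes of $\Ql$-sheaves, $\ell\nmid q$, and identify $\Ql$ with $\mathbb C$. Schemes and complexes descend to some finite subfield, which defines weights. Morphisms and cohomology are taken over $\Bbbk$. Functors are derived, and Tate twists are omitted. We use the following standard results.

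\begin{enumerate}[label=(P\arabic*)]
\item \cite[1.4.24, 4.1.1]{BBD}. If $U$ is affine and $N\in{}^pD^{\le i}(U)$, then $H^j(U,N)=0$ for $j>i$. If a perverse sheaf $K$ has no constituent supported in a closed subset $i:T\hookrightarrow X$, then $i^*K\in{}^pD^{\le-1}$ and $i^!K\in{}^pD^{\ge1}$.

\item \cite{WeilII}, \cite[5.1.14, 5.1.15, 5.3.2]{BBD}. The functors $g^*,g_!$ preserve upper bounds on weights, and $g^!,g_*$ preserve lower bounds. External products and intermediate extensions preserve purity. A morphism defined over a finite field, from a complex of weights $\le\omega$ to one of weights $\ge\omega+1$, becomes zero over $\Bbbk$.

\item \cite[5.3.8, 5.4.5, 5.4.10]{BBD}. A pure complex is a direct sum of shifts of simple perverse sheaves. If $g$ is projective and $K$ is pure perverse, a relatively ample class induces an isomorphism ${}^pH^{-1}g_*K\to{}^pH^1g_*K$. In particular, on a projective scheme $X$ an ample class induces an isomorphism $H^{-1}(X,K)\to H^1(X,K)$.

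\item \cite[Th.~finitude]{SGA45}, \cite[Lemma~3.3]{Bei}; see also~\cite{dC}. Let $N$ be a complex on $X$, and let $i:G\hookrightarrow X$ be the inverse image of a general hyperplane under a morphism $X\to\PP^n$. Then the cycle class of $G$ gives an isomorphism $i^*N\to i^!N[2]$. Consequently $i^*N[-1]$ is pure perverse if $N$ is. If $X\to\PP^n$ is a locally closed embedding and $N$ is perverse, then $H^j(X,N)\to H^j(G,N)$ is bijective for $j<-1$.

\item \cite{KL}, \cite[1.2--1.3]{Lau}. Write $\cL(h)$ for the pullback of the Artin--Schreier sheaf of $\psi$ by a function $h$. Over any base, the Fourier transforms with kernel $\cL(y\cdot\xi)$ defined with and without compact supports agree under the natural map. They give an equivalence that preserves perversity and purity, and takes constant sheaves to complexes supported at the origin. Moreover, $\cL(zt)$ has no cohomology on $\A^1_t$, with or without compact supports, when $z\ne0$.
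\end{enumerate}

Let $D$ be a Cartier divisor supported in a closed subset $i:T\hookrightarrow X$. Its cycle class gives a morphism $i^*N\to i^!N[2]$, and hence a Gysin map
\[
 \gamma_D:H^j(T,N)\longrightarrow H^{j+2}_T(X,N)\longrightarrow H^{j+2}(X,N),
\]
together with variants with supports. This map is additive in $D$, natural in $N$, and compatible with pullback. We write $D\alpha$ for the cup product with $c_1(\cO(D))$, so that $D\alpha=\gamma_D(\alpha|_T)$. By adjunction, $\gamma_D$ has the following locality property: if $D$ and $D'$ agree near an open subset $\Omega\subseteq T$, then $\gamma_D=\gamma_{D'}$ on the image of $H^j_c(\Omega,N)$.

\subsection{Three consequences}

\begin{lemma}\label{lem:extend}
\textup{(a)} Let $N$ be a complex of weights $\le\omega$ on $X$ that is perverse and pure of weight $\omega$ on an open subset $U$. Let $I$ be the intermediate extension of $N|_U$. Then the identity of $N|_U$ extends to a morphism $N\to I$. If $X$ is projective and $\alpha\in H^{-1}(X,N)$ is nonzero on $U$, then $A\alpha\ne0$ for every ample $\mathbb Q$-divisor $A$.

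\textup{(b)} Let $\pi:X'\to X$ be projective and an isomorphism over $U$. Let $K$ be pure perverse on $X$, with no constituent supported outside $U$, and let $K'$ be the intermediate extension of $K|_U$ to $X'$. Every morphism $\pi^*K\to K'$ that is the identity on $U$ induces injections $H^j(X,K)\to H^j(X',K')$.
\end{lemma}

\begin{proof}
(a) Let $i$ be the inclusion of $X\setminus U$. The obstruction to the extension is a morphism $i^*N\to i^!I[1]$ defined over a finite field. It vanishes by (P2). The image of $\alpha$ in $H^{-1}(X,I)$ is nonzero, so (P3) gives the last assertion.

(b) By (P3), $\pi_*K'$ is the sum of $K$ and a complex supported outside $U$. The composite $K\to\pi_*K'\to K$ is the identity on $U$, and hence everywhere.
\end{proof}

\begin{lemma}\label{lem:primitive}
Let $T$ be projective, let $M$ be very ample, and let $N\in{}^pD^{\le j}(T)$. If $\alpha\in H^j(T,N)$ and $M\alpha=0$, then $\alpha|_G=0$ for a general $G\in|M|$.
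\end{lemma}

\begin{proof}
By (P4), $H^j(G,N)=H^{j+2}_G(T,N)$. Since $H^{j+1}(T\setminus G,N)=0$ by (P1), the map $\gamma_G$ is injective.
\end{proof}

\begin{lemma}\label{lem:coinv}
Let $g:Y\to\PP^1$ be proper, with $F=g^*[0]$ a Cartier divisor, and let $N$ be a complex on $Y$. Let $\cG_{\rm co}$ be the space of monodromy coinvariants of the generic stalk of $\cG=R^{-1}g_*N$. Then $\gamma_F$ factors as
\[
 H^{-1}(F,N)\longrightarrow\cG_{\rm co}\longrightarrow H^1(Y,N),
\]
where the first map is given by specialization. The second map is injective if $N$ is pure.
\end{lemma}

\begin{proof}
By proper base change, $\gamma_F$ is the map $\gamma_{[0]}$ for the complex $C=g_*N$ on $\PP^1$. Apply naturality to
\[
 C\longleftarrow\tau_{\le-1}C\longrightarrow\cG[1]\longrightarrow\cG_{\rm co}[1],
\]
where the last term is a shifted constant sheaf. The left arrow is bijective on stalks in degree $-1$. The other two arrows are bijective on $H^1(\PP^1,\cdot)$, and for a constant sheaf $\gamma_{[0]}$ is an isomorphism. This gives the factorization. If $N$ is pure, then $C$ is a sum of shifted sheaves by (P3), so $\tau_{\le-1}C$ is a direct summand.
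\end{proof}

\section{A positivity theorem for effective divisors}\label{sec:positivity}

\subsection{Fiber powers of a pencil}

\begin{proposition}\label{prop:pencil}
Let $X$ be an integral projective variety, let $g:X\to\PP^1$ be surjective, and write $F=g^*[0]=E+E'$ with $E,E'$ effective Cartier divisors. Let $A$ be ample, let $c>0$ be rational, and let $\lambda_1,\dots,\lambda_h$ be the conjugates of an algebraic number. Suppose that for each $j$ there are a pure perverse sheaf $K_j$ and a nonzero $\alpha_j\in H^{-1}(X,K_j)$ with
\[
 \alpha_j|_{E\cap E'}=0,\qquad E\alpha_j=\lambda_jF\alpha_j,\qquad A\alpha_j=cF\alpha_j .
\]
Then $|\lambda_j|\le1$ for all $j$.
\end{proposition}

\begin{proof}
After multiplying $A$ and $c$ by an integer, we may assume that $A$ and $A-E$ are globally generated.

\emph{One factor.}
By (P3), $F\alpha_j=c^{-1}A\alpha_j\ne0$, so $\alpha_j$ is nonzero on every fiber of $g$. The open subsets $\Omega=F\setminus E'$ and $\Omega'=F\setminus E$ of $F$ are disjoint, with complement $E\cap E'$. Hence
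\[
 \alpha_j|_F=\beta_j+\beta_j',
\]
where $\beta_j$ comes from $H_c^{-1}(\Omega,K_j)$ and $\beta_j'$ comes from $H_c^{-1}(\Omega',K_j)$. We have $E=F$ near $\Omega$ and $E=0$ near $\Omega'$. Locality gives $\gamma_F(\beta_j)=E\alpha_j=\lambda_j\gamma_F(\alpha_j|_F)$. Put $\cG_j=R^{-1}g_*K_j$. By Lemma~\ref{lem:coinv},
\begin{equation}\label{eq:coinv}
 \beta_j\ \text{ and }\ \lambda_j\alpha_j|_F\ \text{ have the same image in }(\cG_j)_{\rm co}.
\end{equation}

\emph{The fiber power.}
Fix $\nu\ge2$ and put $n=h\nu$. Partition $\{1,\dots,n\}$ into blocks $I_1,\dots,I_h$ of size $\nu$, and let $j(i)$ be the index of the block containing $i$. Identify $\PP^1\setminus\{0\}$ with $\A^1$, and choose a dense open $U\subseteq\A^1$ on which all $\cG_j$ are lisse. Let $\Lambda\subset\A^n$ be a line cut out by $n-1$ successively general hyperplanes. Its closure $\overline\Lambda\subset(\PP^1)^n$ projects isomorphically onto each factor, and the one point of $\overline\Lambda\setminus\Lambda$ projects to $0\in\PP^1$ in each factor.

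Let $Y\subset X^n$ be the inverse image of $\overline\Lambda$. It is flat over $\overline\Lambda\cong\PP^1$, and its fiber over $0$ is $F_Y=F^n$. Put
\[
 N=\Bigl(\bigotimes_i\mathrm{pr}_i^*K_{j(i)}\Bigr)[1-n],\qquad
 \alpha=\prod_i\mathrm{pr}_i^*\alpha_{j(i)}\in H^{-1}(Y,N).
\]
By (P4), $N$ is perverse and pure on $Y\setminus F_Y$, and by (P2) it has no larger weights on $Y$. By the K\"unneth formula, $\alpha$ is nonzero on every fiber, and hence on $Y\setminus F_Y$. The last assertion of (P4), applied to the dual of the lisse sheaf $\boxtimes_i\cG_{j(i)}$ on $U^n$, gives
\begin{equation}\label{eq:line}
 \bigl(\boxtimes_i\cG_{j(i)}\big|_{\Lambda\cap U^n}\bigr)_{\rm co}=\bigotimes_i(\cG_{j(i)})_{\rm co}.
\end{equation}

Write $A_i$ and $E_i$ for the pullbacks of $A$ and $E$ from the $i$th factor. Then $A_i\alpha=cF_Y\alpha$. The ideals
\[
 \mathfrak a_j=\sum_{i\in I_j}\cO_Y(-E_i),\qquad 1\le j\le h,
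\]
are trivial outside $F_Y$. Let $\widetilde Y\to Y$ be the blow-up of their product, and let $D_j$ be the Cartier divisor defined by $\mathfrak a_j$ on $\widetilde Y$. We keep the same notation for objects pulled back to $\widetilde Y$.

\emph{The action of $D_j$.}
We claim that
\begin{equation}\label{eq:Dj}
 D_j\alpha=\lambda_j^\nu F_Y\alpha\qquad\text{in }H^1(\widetilde Y,N).
\end{equation}
Expand $\alpha|_{F_Y}=\bigotimes_i(\beta_{j(i)}+\beta'_{j(i)})$. Each of the $2^n$ terms comes from the compactly supported cohomology of a product of copies of $\Omega$ and $\Omega'$. Near such a product, $\mathfrak a_j$ equals $\cO_Y(-F_Y)$ if all the factors indexed by $I_j$ are $\Omega$, and it is the unit ideal otherwise. In particular, the blow-up is an isomorphism there. By locality,
\[
 D_j\alpha=\gamma_{F_Y}\Bigl(\bigotimes_i\zeta_i\Bigr),\qquad
 \zeta_i=\begin{cases}\beta_j,&i\in I_j,\\ \alpha_{j(i)}|_F,&i\notin I_j.\end{cases}
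\]
Specialization commutes with products. By \eqref{eq:coinv} and \eqref{eq:line}, the classes $\bigotimes_i\zeta_i$ and $\lambda_j^\nu\alpha|_{F_Y}$ have the same image in the coinvariants. Lemma~\ref{lem:coinv} now proves \eqref{eq:Dj}.

\emph{An ample class.}
The sheaf $\mathfrak a_j\otimes\cO_Y(\sum_{i\in I_j}A_i)$ is globally generated, because $A$ and $A-E$ are. Hence
\[
 M_t=t\sum_{i=1}^nA_i-\sum_{j=1}^hD_j
\]
is nef on $\widetilde Y$ for $t=1$. It is ample for large $t$, and therefore for every rational $t>1$. By Lemma~\ref{lem:extend}(a),
\[
 0\ne M_t\alpha=\Bigl(tcn-\sum_j\lambda_j^\nu\Bigr)F_Y\alpha
\]
for all these $t$. The number $\sum_j\lambda_j^\nu$ is rational, so it is at most $cn=ch\nu$. By Dirichlet's approximation theorem, there are arbitrarily large $\nu$ with $\operatorname{Re}\lambda_j^\nu\ge|\lambda_j|^\nu/2$ for every $j$. For these $\nu$ we get $|\lambda_j|^\nu\le2ch\nu$, and the proposition follows.
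\end{proof}

\subsection{Effective divisors}

\begin{theorem}\label{thm:positivity}
Let $X$ be an integral projective variety, $M$ an ample divisor, and $Z$ an effective Cartier divisor. Let $\mu=\mu_1,\dots,\mu_h$ be the conjugates of a real algebraic number $\mu$. Suppose that for each $j$ there are a pure perverse sheaf $K_j$ and a nonzero $\alpha_j\in H^{-1}(X,K_j)$ with
\[
 Z\alpha_j=\mu_jM\alpha_j,\qquad(M\alpha_j)|_Z=0 .
\]
Then $\mu\ge0$.
\end{theorem}

\begin{proof}
Assume $\mu\ne0$. After replacing $M$ by a multiple, we may suppose that $M$ and $L=M+Z$ are very ample and that $|\mu_j|<1$ for all $j$. The component of $\alpha_j$ in the constituents of $K_j$ supported on $Z$ is annihilated by $M$, so it is zero by (P3). We discard these constituents.

We have $L\alpha_j=(1+\mu_j)M\alpha_j$. Also $\mu_jM^2\alpha_j=\gamma_Z((M\alpha_j)|_Z)=0$, so $ML\alpha_j=0$. Choose a general $G\in|M|$ and then a general $G'\in|L|$. Lemma~\ref{lem:primitive} on $X$ gives $(L\alpha_j)|_G=0$. The restrictions of $K_j$ to $Z$ and to $G$ lie in ${}^pD^{\le-1}$, so the same lemma on $Z$ and on $G$ gives
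\begin{equation}\label{eq:three}
 \alpha_j|_{Z\cap G}=0,\qquad\alpha_j|_{Z\cap G'}=0,\qquad\alpha_j|_{G\cap G'}=0 .
\end{equation}

Let $\pi:X'\to X$ be the blow-up of the product of the ideals
\[
 \cO(-G')+\cO(-G-Z)\qquad\text{and}\qquad\cO(-G')+\cO(-G).
\]
Let $B$ and $B_1$ be the divisors they define on $X'$. Omitting $\pi^*$, we have $B_1\le G$ and $B_1\le B\le B_1+Z$. The divisor $B_1$ lies over $G\cap G'$, and $B-B_1$ lies over $Z\cap G'$. By \eqref{eq:three}, $B_1\alpha_j=B\alpha_j=0$ in $H^1(X',\pi^*K_j)$.

The pencil spanned by $G+Z$ and $G'$ defines a morphism $X'\to\PP^1$ whose fiber over $0$ is
\[
 F=G+Z-B=E+E',\qquad E=G-B_1,\quad E'=Z-(B-B_1).
\]
Both $E$ and $E'$ are effective. Their intersection lies over $G\cap Z$, so $\alpha_j$ vanishes on it. For a large integer $c$, the divisor $A=cL-B-B_1$ is ample, and
\[
 E\alpha_j=M\alpha_j=\frac1{1+\mu_j}F\alpha_j,\qquad A\alpha_j=cL\alpha_j=cF\alpha_j .
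\]
By Lemma~\ref{lem:extend}, $\alpha_j$ has a nonzero image in the cohomology of a pure perverse sheaf on $X'$, and this image satisfies the same relations. Proposition~\ref{prop:pencil} gives $|1+\mu|\ge1$. Since $|\mu|<1$, we conclude that $\mu\ge0$.
\end{proof}

\section{Fourier sheaves and the spectral gap}\label{sec:gap}

Until Section~\ref{subsec:arbitrary} we assume that $d\ge2$ and that $\cS$ is smooth and irreducible. Nothing is assumed at infinity. For $b\in V$, put
\[
 K_b=\mathrm{pr}_!\,\cL\bigl(y\cdot(\xi-b)\bigr)[2d-1],\qquad\mathrm{pr}:\A^d_y\times\cS\to\A^d_y .
\]
This is the Fourier transform of the constant perverse sheaf on $\cS-b$. By (P5), it is a simple pure perverse sheaf, and it is not supported at the origin. Since $K_b=K_0\otimes\cL(-b\cdot y)$, we identify the stalk and the local cohomology of $K_b$ at the origin with those of $K_0$. Integrating first in $y$ shows that
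\begin{equation}\label{eq:offS}
 H_c^*(\A^d,K_b)=0\qquad(b\notin S).
\end{equation}
Let $\overline K_b$ be the intermediate extension of $K_b$ to $\PP^d$. We write $H$ for the hyperplane class and $H_\infty$ for the hyperplane at infinity.

\subsection{Behavior at infinity}

\begin{lemma}\label{lem:infinity}
For $b\in S$, the restriction of $\overline K_b$ to $H_\infty$ is supported at the point $[\nabla Q(b)]$. The map $H^1_c(\A^d,K_b)\to H^1(\PP^d,\overline K_b)$ is injective.
\end{lemma}

\begin{proof}
We first record a consequence of (P5). Let $g$ be a function on a scheme $T$. Then the $*$-extension of $\cL(z/g)$ from $\{g\ne0\}\times\A^1_z$ to $T\times\A^1_z$ vanishes along $g=0$. Indeed, its $!$-extension and its $*$-extension are, up to shift, the two Fourier transforms over $T$ of the constant sheaf on the closed subscheme $\{gt=1\}\subset T\times\A^1_t$.

Translate so that $b=0$. By (P5), $K_0$ may also be defined with $\mathrm{pr}_*$. By proper base change, it suffices to show that the $*$-extension of $\cL(y\cdot\xi)$ to $\PP^d\times\overline\cS$ vanishes at each point $(v,\xi)$ with $v\in H_\infty$ and $v\ne[\nabla Q(0)]$. In homogeneous coordinates the phase is $z/(y_0\xi_0)$, where $z=\sum_{i\ge1}y_i\xi_i$.

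Suppose that $\xi$ is not the origin. Since $d\ge2$, we can choose dual linear coordinates with $v_1\ne0$ and $\xi_2\ne0$. On the chart $y_1=\xi_2=1$, the function $z$ can replace the coordinate $y_2$. The first paragraph applies with $g=y_0\xi_0$. If $\xi$ is the origin, take $\xi_0=1$. The assumption on $v$ makes $(y_0,z)$ a smooth map to $\A^2$ near $(v,0)$, and we conclude by smooth base change.

Finally, $\overline K_b|_{H_\infty}\in{}^pD^{\le-1}$ is supported at a point. Hence $H^0(H_\infty,\overline K_b)=0$, which gives the injectivity.
\end{proof}

\subsection{The class of one frequency}

Let $\pi:\widetilde\A\to\A^d$ be the blow-up of the origin, with exceptional divisor $E$. Let $\widetilde K_0$ be the intermediate extension of $K_0|_{\A^d\setminus\{0\}}$ to $\widetilde\A$. The stalk of $K_0$ at the origin vanishes in degrees $\ge0$. In degree $-1$ it is $H_c^{2d-2}(\cS,\Ql)$, which is one-dimensional. Fix a generator $\beta$.

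\begin{lemma}\label{lem:local}
There are a class $\epsilon\in H^1_{\{0\}}(\A^d,K_0)$ and a morphism $\phi:\pi^*K_0\to\widetilde K_0$, equal to the identity outside $E$, with the following properties.
\begin{enumerate}[label=\textup{(\roman*)}]
\item $\gamma_E(\phi\beta)=\phi\epsilon$ in $H^1_E(\widetilde\A,\widetilde K_0)$.
\item For every $b\in S$ there is $\alpha_b\in H^{-1}(\PP^d,\overline K_b)$ whose stalk at the origin is $\beta$ and for which $H\alpha_b=e\,\epsilon$.
\end{enumerate}
\end{lemma}

\begin{proof}
\emph{The morphism $\phi$.}
By (P3), $\pi_*\widetilde K_0=K_0\oplus\bigoplus_iW^i[-i]$, where the $W^i$ are vector spaces placed at the origin. Thus
\[
 H^{-1}(E,\widetilde K_0)=\Ql\beta\oplus W^{-1},\qquad H^1(E,\widetilde K_0)=W^1 .
\]
Since $-E$ is relatively ample, cup product with $E$ maps $W^{-1}$ bijectively onto $W^1$. We add to the inclusion $K_0\to\pi_*\widetilde K_0$ a morphism $K_0\to W^{-1}[1]$, chosen so that the image of $\beta$ is annihilated by $E$. Let $\phi$ be the adjoint morphism. By Lemma~\ref{lem:primitive}, $\phi\beta$ vanishes on a general hyperplane of $E$.

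\emph{The class $\epsilon$.}
Choose a general $\theta\in\Bbbk^d$, and put $G=\{y:\theta\cdot y=0\}$. The projection $\rho:\cS\to\A^d/\Bbbk\theta$ is finite and flat of degree $e$. It is \'etale at every $b\in S$, because $\theta\cdot\nabla Q(b)\ne0$. The trace splits $\rho_*\Ql$ as $\Ql\oplus\mathcal M$. By base change, $K_0|_G[-1]$ is the Fourier transform of $\rho_*\Ql[d-1]$. Therefore
\begin{equation}\label{eq:split}
 K_0|_G=\Ql{}_{,\{0\}}[1]\oplus N .
\end{equation}
The stalk of $N$ at the origin vanishes in degree $-1$, since that of $K_0$ is one-dimensional. Let $\delta\in H^{-1}_{\{0\}}(G,K_0)$ be the class in the first summand with stalk $\beta$, and set $\epsilon=\gamma_G(\delta)$.

\emph{Proof of \textup{(i)}.}
Write $\pi^*G=E+\widetilde G$ and $T=E\cap\widetilde G$. By additivity,
\[
 \phi\epsilon=\gamma_E(\phi\beta)+\gamma_{\widetilde G}(\delta'),\qquad
 \delta'=(\phi\delta)|_{\widetilde G}\in H^{-1}_T(\widetilde G,\widetilde K_0).
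\]
The divisor $\widetilde G$ is the inverse image of a general hyperplane under $\widetilde\A\to\PP^{d-1}$. Hence $\widetilde K_0|_{\widetilde G}[-1]$ is pure perverse. Its direct image on $G$ is the sum of a complex supported at the origin and a perverse sheaf $I$ with no constituent at the origin. Since $H^0_{\{0\}}(G,I)=0$ by (P1), the map $H^{-1}_T(\widetilde G,\widetilde K_0)\to H^{-1}(T,\widetilde K_0)$ is injective. It sends $\delta'$ to $(\phi\beta)|_T=0$. Thus $\delta'=0$.

\emph{Proof of \textup{(ii)}.}
Put $\Sigma=\{z\in\Bbbk:b+z\theta\in\cS\}$. Regard $\theta$ as a map $\A^d\to\A^1_t$. Integration along its fibers gives
\begin{equation}\label{eq:theta}
 \theta_!K_b=\bigoplus_{z\in\Sigma}\cL(zt)[1].
\end{equation}
Taking the stalk at $t=0$ identifies $H^{-1}_c(G,K_b)$ with the space $(\rho_*\Ql)_{\rho(b)}$ of functions on $\Sigma$. The two summands of \eqref{eq:split}, twisted by $\cL(-b\cdot y)$, correspond to the constant functions and to the functions of trace zero. We scale the identification so that $\delta$ is the constant function $\1$.

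The Gysin map $H^{-1}_c(G,K_b)\to H^1_c(\A^d,K_b)$ respects the decomposition \eqref{eq:theta}. It vanishes on the summands with $z\ne0$ and is injective on the summand with $z=0$. Hence
\[
 \epsilon=\gamma_G(\1)=\gamma_G(\1_{\{0\}})\ne0\qquad\text{in }H^1_c(\A^d,K_b).
\]
By Lemma~\ref{lem:infinity}, this class remains nonzero in $H^1(\PP^d,\overline K_b)$. By (P3), there is a unique $\alpha_b$ with $H\alpha_b=e\,\epsilon$. It remains to compute its stalk.

The projective closures of the hyperplanes $\theta\cdot y=t$ have a common part at infinity, on which $\overline K_b$ vanishes by Lemma~\ref{lem:infinity}. So $\alpha_b$ defines a class in $H^{-1}(\A^1,\theta_!K_b)$. Only the summand $z=0$ of \eqref{eq:theta} has global sections. The restriction of $\alpha_b$ to the closure of $G$ is therefore $c\1_{\{0\}}$ for some scalar $c$. Applying the Gysin map gives $H\alpha_b=c\,\epsilon$, so $c=e$.

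The function $\1_{\{0\}}$ has trace one, since $\rho$ is \'etale at $b$. Thus $e\1_{\{0\}}-\1$ has trace zero and belongs to the summand $N$. It contributes nothing to the stalk at the origin, and so $\alpha_b$ has the same stalk as $\delta$, namely $\beta$.
\end{proof}

\subsection{The Lang map and the eigenvalue bound}

The Lang map $\wp(x)=(x_i^q-x_i)_i$ is a finite \'etale endomorphism of $\A^d$ with $\wp^{-1}(0)=V$. It extends to a finite endomorphism of $\PP^d$ with $\wp^*H=qH$. Put $K=\wp^*K_0$. For $a\in V$, let $\beta_a$ and $\epsilon_a$ be the pullbacks of $\beta$ and $\epsilon$ at $a$. For a function $v$ on $V$, define
\[
 \epsilon(v)=\sum_{a\in V}v(a)\epsilon_a\in H^1_c(\A^d,K).
\]
Let $X$ be the blow-up of $\PP^d$ at all points of $V$, with exceptional divisors $E_a$. Let $\widetilde K$ be the intermediate extension of $K|_{\A^d\setminus V}$ to $X$, and let $\overline K$ be that of $K$ to $\PP^d$. The morphism $\wp^*\phi$, defined over $\A^d$, glues with the identity outside the $E_a$ by Mayer--Vietoris. We use the resulting morphism to transfer classes from $(\PP^d,\overline K)$ to $(X,\widetilde K)$.

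\begin{lemma}\label{lem:classes}
One has $\epsilon(v)=\epsilon(\Pi v)$ for every $v$. For every nonzero $u\in\cH$ there is a nonzero $\alpha\in H^{-1}(X,\widetilde K)$ such that
\[
 H\alpha=\frac eq\,\epsilon(u),\qquad E_a\alpha=u(a)\,\epsilon_a\quad(a\in V).
\]
\end{lemma}

\begin{proof}
For $b\in V$ we have $b\cdot\wp(x)=(b\cdot x)^q-b\cdot x$. This trivializes $\wp^*\cL(-b\cdot y)$ and gives an isomorphism $\wp^*K_b\cong K$. At $a\in V$, it differs from our identification of $K_b$ with $K_0$ at the origin by the factor $\psi_b(a)$. (We fix the sign convention for the Artin--Schreier sheaf so that the factor is $\psi_b(a)$ and not its inverse.) Consequently, the pullback of $\epsilon\in H^1_c(\A^d,K_b)$ is $\epsilon(\psi_b)$. By \eqref{eq:offS}, this is zero for $b\notin S$, which proves the first assertion.

For $b\in S$, Lemma~\ref{lem:extend}(a) extends the isomorphism to a morphism $\wp^*\overline K_b\to\overline K$. Let $\alpha_b'\in H^{-1}(\PP^d,\overline K)$ be the image of $\wp^*\alpha_b$. By Lemma~\ref{lem:local}(ii), its stalk at $a$ is $\psi_b(a)\beta_a$, and $qH\alpha'_b=e\,\epsilon(\psi_b)$. For $u=\sum_bc_b\psi_b$, the class $\sum_bc_b\alpha_b'$ has stalks $u(a)\beta_a$, so it is nonzero. Its transfer $\alpha$ to $X$ is nonzero by Lemma~\ref{lem:extend}(b). The formula for $E_a\alpha$ is Lemma~\ref{lem:local}(i).
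\end{proof}

\begin{proposition}\label{prop:core}
Let $P\in\Bbbk[x]$ be nonzero of degree $D$, with zero scheme $Z\subset\A^d$. Let $w:V\to\mathbb Z_{\ge0}$, and suppose that $P$ vanishes to order at least $w(a)$ at each $a\in V$. Let $\lambda$ be a real algebraic number. Suppose that for each conjugate $\lambda_j$ of $\lambda$ there is a choice of the character $\psi$ for which some nonzero $u_j\in\cH$ satisfies
\[
 \Pi(wu_j)=\lambda_ju_j,\qquad\epsilon(u_j)|_Z=0\ \text{ in }H^1_c(Z,K).
\]
Then $\lambda\le eD/q$.
\end{proposition}

\begin{proof}
Let $\overline Z\subset\PP^d$ be the closure of $Z$. On $X$, the divisor $Z'=\overline Z-\sum_aw(a)E_a$ is effective and lies over $\overline Z$. For a large integer $c>q$, the divisor $M=cH-\sum_aE_a$ is ample. Let $\alpha_j$ be the class attached to $u_j$ by Lemma~\ref{lem:classes}. Then
\[
 M\alpha_j=\Bigl(\frac{ec}q-1\Bigr)\epsilon(u_j),\qquad
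 Z'\alpha_j=\frac{eD}q\epsilon(u_j)-\epsilon(wu_j)=\Bigl(\frac{eD}q-\lambda_j\Bigr)\epsilon(u_j).
\]
The hypothesis implies that $\epsilon(u_j)$ vanishes in $H^1(\overline Z,\overline K)$, and hence on $Z'$. Theorem~\ref{thm:positivity}, with $\mu=(eD-q\lambda)/(ec-q)$, gives the result.
\end{proof}

\subsection{Arbitrary hypersurfaces}\label{subsec:arbitrary}

We now drop all assumptions on $S$.

\begin{theorem}\label{thm:weighted}
Let $P$, $D$ and $w$ be as in Proposition~\ref{prop:core}. Suppose that $u\ne0$, that $\Pi(wu)=\lambda u$, and that $u=\Pi v$ for a function $v$ vanishing at the zeros of $P$. Then $\lambda\le eD/q$. In particular, if $P$ has fewer than $s(S)$ zeros in $V$, then $\|\Pi w\Pi\|\le eD/q$.
\end{theorem}

\begin{proof}
The graph $\{(\xi,\eta):\eta=Q(\xi)\}\subset\A^{d+1}$ is smooth and irreducible of degree $e$. On functions that do not depend on the last variable, its projection acts as $\Pi$. Regarding $u,v,w,P$ as such functions, we may assume that $d\ge2$ and that $\cS$ is smooth and irreducible.

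The class $\epsilon(u)=\epsilon(v)$ is a combination of classes supported at points outside $Z$. Hence it restricts to zero on $Z$. The identities $\Pi(wu)=\lambda u$ and $u=\Pi v$ persist after applying any automorphism of $\mathbb C$, so Proposition~\ref{prop:core} applies.

For the last assertion, an element of $\cH$ orthogonal to all the functions $\Pi v$ as above is supported on the zeros of $P$, and so it is zero. Thus every eigenvector in $\cH$ has the required form.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:gap}]
Suppose that $u\in\cH$ and $\Pi(\1_Zu)=\lambda u$ with $\lambda\ne1$. Then $u=\Pi v$ for $v=(1-\lambda)^{-1}(1-\1_Z)u$. Apply Theorem~\ref{thm:weighted} with $w=\1_Z$.
\end{proof}

\section{Polynomials with few zeros and the sharp extension estimate}\label{sec:main}

\subsection{Two counting lemmas}

\begin{lemma}\label{lem:projection}
Let $B\subseteq V$ and $N\le q^n/2$. If $|\pi(B)|\le N$ for every linear map $\pi:V\to\F_q^n$, then $|B|\le2N$.
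\end{lemma}

\begin{proof}
Assume that $B$ is nonempty. By Cauchy--Schwarz, each $\pi$ has at least $|B|^2/N$ pairs $(x,y)\in B^2$ with $\pi(x)=\pi(y)$. The average number of such pairs is at most $|B|+|B|^2q^{-n}$.
\end{proof}

The next lemma is a variant of the bound of Nie and Wang~\cite{NW} for finite degree closures.

\begin{lemma}\label{lem:closure}
Let $T$ be a positive integer, and let $A\subseteq\F_q^n$ satisfy $|A|<T^n$. The polynomials of degree at most $nT$ that vanish on $A$ have at most $n\lceil q/T\rceil^{n-1}|A|$ common zeros in $\F_q^n$.
\end{lemma}

\begin{proof}
Let $B$ be the set of common zeros. Let $\Delta\subseteq\{0,\dots,q-1\}^n$ be the set of exponents of the standard monomials of the ideal of $B$, for any monomial order. Then $|\Delta|=|B|$, and $\Delta$ is closed under decreasing coordinates.

Put $\Delta_0=\Delta\cap\{0,\dots,T-1\}^n$. The monomials in $\Delta_0$ have degree at most $nT$ and are linearly independent on $B$. They are therefore independent on $A$, and $|\Delta_0|\le|A|<T^n$. It follows that every element of $\Delta$ has a coordinate smaller than $T$. Reduction of the coordinates modulo $T$ thus maps $\Delta$ to $\Delta_0$ with fibers of size at most $n\lceil q/T\rceil^{n-1}$.
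\end{proof}

\subsection{The auxiliary polynomial}

\begin{proposition}\label{prop:polynomial}
For every real $\kappa\ge1$ there are $c_\kappa,C_\kappa>0$ with the following property. If $w:V\to\mathbb Z_{\ge0}$ and $N=\sum_aw(a)^\kappa\le c_\kappa q^\kappa$, then some $P\in\Bbbk[x]$ of degree at most $C_\kappa q$ vanishes to order at least $w(a)$ at each $a\in V$ and has at most $C_\kappa N$ zeros in $V$.
\end{proposition}

\begin{proof}
Since $\Bbbk$ is infinite, a general member of a linear space of polynomials vanishes on $V$ only at the common zeros of that space. We use this in both cases below.

Suppose first that $\kappa=n$ is an integer. Let $B\subseteq V$ be the set of common zeros of all polynomials of degree at most $nq$ with the prescribed orders of vanishing. Fix a linear map $\pi:V\to\F_q^n$. The polynomials in $n$ variables of degree less than $q$ in each variable correspond bijectively to the functions on $\F_q^n$. Vanishing to order $w(a)$ at $\pi(a)$ for all $a$ imposes at most
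\[
 \sum_a\binom{w(a)+n-1}n\le N
\]
linear conditions. The resulting space of functions has at most $N$ common zeros, and these include $\pi(B)$. Lemma~\ref{lem:projection} gives $|B|\le2N$ if $c_\kappa\le1/2$.

Now let $n-1<\kappa<n$, and choose $\eta>0$ with $(n-1)(1+\eta)\le\kappa\le n(1-\eta)$. For $j\ge0$, put $A_j=\{a:2^{j-1}<w(a)\le2^j\}$. For small $c_\kappa$,
\[
 \sum_j2^{j\kappa}|A_j|\le2^\kappa N\le q^\kappa/(n2^n).
\]
We keep only those $j$ for which $A_j$ is nonempty. For them $x_j=q/2^j\ge1$ and $|A_j|\le x_j^\kappa$. Put
\[
 \tau_j=\max\{2^{-j\eta},x_j^{-\eta}\},\qquad T_j=\lfloor x_j\tau_j\rfloor+1 .
\]
Then $T_j\le2x_j\tau_j$, $T_j^n>|A_j|$, and $\lceil q/T_j\rceil^{n-1}\le2^{n-1}2^{j\kappa}$. Apply Lemma~\ref{lem:closure} to every linear image of $A_j$ in $\F_q^n$, and then Lemma~\ref{lem:projection}. We obtain a polynomial $P_j$ of degree at most $nT_j$ that vanishes on $A_j$ and has at most $n2^n2^{j\kappa}|A_j|$ zeros in $V$. The product $P=\prod_jP_j^{2^j}$ has the required orders of vanishing and at most $n2^{n+\kappa}N$ zeros. Its degree is at most $2nq\sum_j\tau_j$, and $\sum_j\tau_j\lesssim_\kappa1$ by summing two geometric series.
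\end{proof}

\subsection{The extension estimate}

\begin{proof}[Proof of Theorem~\ref{thm:main}]
Write $s=s(S)$ and $\kappa=r/(r-2)$. The extension of $f=1$ has value $1$ at the origin, so $R_S^*(2\to r)\ge1$. If $u\in\cH$ is supported on $s$ points, H\"older's inequality gives $\|u\|_r\ge s^{1/r-1/2}\|u\|_2$. This proves the lower bound.

For the upper bound, let $w\ge0$ satisfy $\|w\|_\kappa=1$. Put
\[
 t=c\min\{q,s^{1/\kappa}\},\qquad w'=\lfloor tw\rfloor,
\]
where $c=c(\kappa)>0$ is small. Then $\sum_aw'(a)^\kappa\le t^\kappa$. Proposition~\ref{prop:polynomial} supplies a polynomial for $w'$ of degree at most $C_\kappa q$, with fewer than $s$ zeros in $V$. It is nonzero because $s\le q^d$. Theorem~\ref{thm:weighted} gives $\|\Pi w'\Pi\|\le C_\kappa e$. Since $tw\le w'+1$,
\[
 \|\Pi w\Pi\|\le\frac{C_\kappa e+1}t\lesssim_\kappa\frac eq\bigl(1+qs^{-1/\kappa}\bigr).
\]
Insert this in \eqref{eq:dual} and use $1/\kappa=1-2/r$.
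\end{proof}

\section{Regular hypersurfaces and spheres}\label{sec:regular}

\subsection{A cohomological vanishing statement}

In this subsection $S$ is regular, so $\cS$ is smooth and irreducible. The first lemma is the cohomological form of optimal Fourier decay. Its proof is the usual pencil argument; compare~\cite[Chapter~5]{Katz}.

\begin{lemma}\label{lem:decay}
For every nonzero $y\in\Bbbk^d$, one has $H^i_c(\cS,\cL(y\cdot\xi))=0$ for $i>d-1$.
\end{lemma}

\begin{proof}
Every hyperplane section of $\overline\cS$ has finitely many singular points. Indeed, take the hyperplane to be a coordinate hyperplane. On the singular locus of the section, all partial derivatives of the homogeneous equation vanish except possibly one. That derivative has degree $e-1\ge1$, and it has no zero on this locus because $\overline\cS$ is smooth. Hence the locus is finite.

Let $h:\mathcal X\to\PP^1_t$ be the flat family of sections $\overline\cS\cap\{y\cdot\xi=t\xi_0\}$. Its fiber at infinity is $\cS_\infty$, so $h$ is smooth over a neighborhood of $\infty$. Over $\A^1$, the space $\mathcal X$ is the disjoint union of $\cS$ and the product of the base locus with $\A^1$. The sheaf $\cL(t)$ has no cohomology on this product. It therefore suffices to show that
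\[
 H^a_c(\A^1,R^bh_*\Ql\otimes\cL(t))=0\qquad\text{for }a+b>d-1 .
\]
For $a=2$ this holds because $R^bh_*\Ql$ is unramified at $\infty$, while $\cL(t)$ is ramified there. It remains to consider $a\le1$ and $b\ge d-1$.

The vanishing cycles of $h$ have finite support and vanish in degrees above $d-2$ \cite[I.4.2 and XIII.2.1]{SGA7}. Hence all specialization maps of $R^bh_*\Ql$ are surjective for $b=d-1$ and bijective for $b\ge d$. Since $\PP^1$ is simply connected, the sheaf is constant for $b\ge d$. For $b=d-1$ it is constant modulo a subsheaf of finite support, which contributes only to $a=0$. Constant sheaves contribute nothing, by (P5).
\end{proof}

\begin{proposition}\label{prop:regular}
Let $w:V\to\mathbb Z_{\ge0}$. Let $P_1,\dots,P_n\in\Bbbk[x]$ have degree at most $D$ and vanish to order at least $w(a)$ at each $a\in V$. If their common zero set $B\subset\A^d$ has dimension at most $d/2$, then $\|\Pi w\Pi\|\le eD/q$.
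\end{proposition}

\begin{proof}
By Lemma~\ref{lem:decay}, the stalks of $K$ outside the finite set $V$ lie in degrees $\le-d$. At the points of $V$ they lie in degrees $\le-1$. The compactly supported cohomology of a sheaf on $B$ vanishes above degree $2\dim B\le d$. Therefore $H^1_c(B,K)=0$. With $U=\A^d\setminus B$, the map $H^1_c(U,K)\to H^1_c(\A^d,K)$ is thus surjective.

Fix $\nu\ge1$. The polynomials $P_i^\nu$ and $x_jP_i^\nu$ embed $U$ in a projective space. Let $P$ be a general linear combination of them, and let $Z$ be its zero scheme. By (P4) and duality, the Gysin map $H^1_c(Z\cap U,K)\to H^3_c(U,K)$ is bijective. Its composite with the restriction from $H^1_c(U,K)$ is cup product with $c_1(\cO_U(Z))=0$. Hence this restriction is zero, and so is the restriction
\[
 H^1_c(\A^d,K)\longrightarrow H^1_c(Z,K).
\]
We may choose $P$ so that this holds for all the finitely many characters $\psi$. Then Proposition~\ref{prop:core}, with the weight $\nu w$, applies to every eigenvalue. It gives $\nu\|\Pi w\Pi\|\le e(\nu D+1)/q$. Let $\nu\to\infty$.
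\end{proof}

\subsection{The endpoint and its consequences}

\begin{proof}[Proof of Theorem~\ref{thm:trace}]
Apply Proposition~\ref{prop:regular} with $w=\1_{B\cap V}$, and use Plancherel.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:regular}]
Let $w\ge0$ satisfy $\|w\|_{m+1}=1$, and put $w_t=\lceil tw\rceil$. Fix a set $I$ of $m+1$ coordinates. On polynomials in these coordinates, vanishing to order $w_t(a)$ at each $a\in V$ imposes at most
\[
 \sum_a\binom{w_t(a)+m}{m+1}=(1+o(1))\frac{t^{m+1}}{(m+1)!}
\]
linear conditions as $t\to\infty$. So there is a nonzero solution $P_I$ of degree at most $(1+o(1))t$. An irreducible variety of dimension greater than $m$ has $m+1$ algebraically independent coordinates. Hence the common zero set of all the $P_I$ has dimension at most $m$. Proposition~\ref{prop:regular} gives $t\|\Pi w\Pi\|\le(1+o(1))et/q$, and therefore $\|\Pi w\Pi\|\le e/q$.

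The estimate at $r=2+2/m$ now follows from \eqref{eq:dual}. Larger exponents follow because $L^r(V)$ norms decrease with $r$. Taking $w$ constant on the support of a nonzero $u\in\cH$ gives $|\supp u|^{-1/(m+1)}\le e/q$, which is the bound for $s(S)$.
\end{proof}

\begin{proof}[Proof of Corollary~\ref{cor:spheres}]
At a singular point of either $Q_0(\xi)=j\xi_0^e$ or $Q_0(\xi)=0$, the gradient of $Q_0$ vanishes. This forces all the homogeneous coordinates to vanish, so $S_j$ is regular. Apply Theorem~\ref{thm:regular} and the Lang--Weil estimate. For $e=2$, use $|S_j|=q^{2m-1}\pm q^{m-1}$, which holds in every characteristic.
\end{proof}

\begin{proof}[Proof of Corollary~\ref{cor:singular}]
We may assume that $q$ is large in terms of $d$ and $e$. Since $\delta\le d-3$, the hypersurface $\overline\cS$ is integral, and $|S|\asymp q^{d-1}$. By Theorem~\ref{thm:main}, it suffices to prove $s(S)\ge(q/e)^{\lfloor n/2\rfloor+1}$.

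Let $u\in\cH$ be nonzero, with spectrum $A\subseteq S$. If $|A|\le q^{d-n}$, the classical uncertainty principle~\cite{DS} gives $|\supp u|\ge q^n$, which is enough. Otherwise, choose an affine subspace $L=b+W\subseteq V$ of dimension $n$ uniformly at random. The variable $|A\cap L|$ has mean $\mu\ge1$ and second moment at most $\mu+\mu^2$. Thus $L$ meets $A$ with probability at least $1/2$.

By Bertini's theorem, a general affine subspace of dimension $n$ cuts $\cS$ in a regular hypersurface of degree $e$. The exceptions lie in a proper closed subset of the Grassmannian whose degree is bounded in terms of $d$ and $e$. They occur with probability $O_{d,e}(1/q)$. So we can choose $L$ meeting $A$ such that $S\cap L$ is regular in $L$. The function
\[
 x\longmapsto\sum_{y\in x+W^\perp}u(y)\psi(-b\cdot y)
\]
on $V/W^\perp$ is then nonzero, has spectrum in $(S\cap L)-b$, and has support of size at most $|\supp u|$. Theorem~\ref{thm:regular} in dimension $n$ completes the proof.
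\end{proof}

\section{A conjecture on minimal supports}\label{sec:conj}

Let $k(S)$ be the largest dimension of an affine subspace of $V$ contained in $S$. Then $s(S)\le q^{d-k(S)}$. In line with the subspace obstruction of Mockenhaupt and Tao~\cite{MT}, we expect this to be the correct order of magnitude.

\begin{conjecture}\label{conj}
If the characteristic is sufficiently large in terms of $d$ and $e$, then every hypersurface $S\subseteq\F_q^d$ of degree $e$ satisfies $s(S)\gtrsim_{d,e}q^{d-k(S)}$.
\end{conjecture}

Some condition on the characteristic $p$ is needed, because the curve $\xi_2=\xi_1^p$ is an additive subgroup. For hypersurfaces with $|S|\asymp q^{d-1}$, Theorem~\ref{thm:main} shows that the conjecture is equivalent to
\[
 R_S^*(2\to r)\lesssim1\quad\Longleftrightarrow\quad r\ge\frac{2(d-k(S))}{d-k(S)-1},
\]
endpoint included. Theorem~\ref{thm:regular} proves the conjecture for regular hypersurfaces with $k(S)=\lfloor(d-1)/2\rfloor$, a class that contains all spheres of nonzero radius in even dimensions. We have not proved it in general.

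\begin{thebibliography}{99}
\small

\bibitem{Bei} A.~Beilinson, \emph{On the derived category of perverse sheaves}, in: $K$-theory, Arithmetic and Geometry, Lecture Notes in Math. 1289, Springer, 1987, 27--41.

\bibitem{BBD} A.~Beilinson, J.~Bernstein and P.~Deligne, \emph{Faisceaux pervers}, Ast\'erisque 100 (1982).

\bibitem{dC} M.~A.~de Cataldo, \emph{The standard filtration on cohomology with compact supports with an appendix on the base change map and the Lefschetz hyperplane theorem}, arXiv:0901.0660.

\bibitem{dCM} M.~A.~de Cataldo and L.~Migliorini, \emph{The Hodge theory of algebraic maps}, Ann. Sci. \'Ecole Norm. Sup. 38 (2005), 693--750.

\bibitem{WeilI} P.~Deligne, \emph{La conjecture de Weil. I}, Publ. Math. IH\'ES 43 (1974), 273--307.

\bibitem{WeilII} P.~Deligne, \emph{La conjecture de Weil. II}, Publ. Math. IH\'ES 52 (1980), 137--252.

\bibitem{SGA45} P.~Deligne, \emph{Cohomologie \'etale} (SGA $4\frac12$), Lecture Notes in Math. 569, Springer, 1977.

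\bibitem{DS} D.~Donoho and P.~Stark, \emph{Uncertainty principles and signal recovery}, SIAM J. Appl. Math. 49 (1989), 906--931.

\bibitem{Dvir} Z.~Dvir, \emph{On the size of Kakeya sets in finite fields}, J. Amer. Math. Soc. 22 (2009), 1093--1097.

\bibitem{DKSS} Z.~Dvir, S.~Kopparty, S.~Saraf and M.~Sudan, \emph{Extensions to the method of multiplicities, with applications to Kakeya sets and mergers}, SIAM J. Comput. 42 (2013), 2305--2328.

\bibitem{Gro} A.~Grothendieck, \emph{Standard conjectures on algebraic cycles}, in: Algebraic Geometry (Bombay, 1968), Oxford Univ. Press, 1969, 193--199.

\bibitem{SGA7} A.~Grothendieck, P.~Deligne and N.~Katz, \emph{Groupes de monodromie en g\'eom\'etrie alg\'ebrique} (SGA 7), Lecture Notes in Math. 288 and 340, Springer, 1972--1973.

\bibitem{IK} A.~Iosevich and D.~Koh, \emph{Extension theorems for the Fourier transform associated with nondegenerate quadratic surfaces in vector spaces over finite fields}, Illinois J. Math. 52 (2008), 611--628.

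\bibitem{IKL} A.~Iosevich, D.~Koh and M.~Lewko, \emph{Finite field restriction estimates for the paraboloid in high even dimensions}, J. Funct. Anal. 278 (2020), 108450.

\bibitem{IM} A.~Iosevich and A.~Mayeli, \emph{Uncertainty principles, restriction, Bourgain's $\Lambda_q$ theorem, and signal recovery}, Appl. Comput. Harmon. Anal. 76 (2025).

\bibitem{Katz} N.~Katz, \emph{Sommes exponentielles}, Ast\'erisque 79 (1980).

\bibitem{KL} N.~Katz and G.~Laumon, \emph{Transformation de Fourier et majoration de sommes exponentielles}, Publ. Math. IH\'ES 62 (1985), 145--202.

\bibitem{LW} S.~Lang and A.~Weil, \emph{Number of points of varieties in finite fields}, Amer. J. Math. 76 (1954), 819--827.

\bibitem{Lau} G.~Laumon, \emph{Transformation de Fourier, constantes d'\'equations fonctionnelles et conjecture de Weil}, Publ. Math. IH\'ES 65 (1987), 131--210.

\bibitem{MT} G.~Mockenhaupt and T.~Tao, \emph{Restriction and Kakeya phenomena for finite fields}, Duke Math. J. 121 (2004), 35--74.

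\bibitem{NW} Z.~Nie and A.~Y.~Wang, \emph{Hilbert functions and the finite degree Zariski closure in finite field combinatorial geometry}, J. Combin. Theory Ser. A 134 (2015), 196--220.

\bibitem{PX} T.~Pham and B.~Xue, \emph{Sharp spherical extension theorem in $\F_q^{2m}$ and applications}, arXiv:2609.39876.

\bibitem{PX2} T.~Pham and B.~Xue, \emph{Sharp spherical $L^p\to L^4$ extension estimates over finite fields in odd dimensions}, arXiv:2610.29664.

\bibitem{Weil} A.~Weil, \emph{Sur les courbes alg\'ebriques et les vari\'et\'es qui s'en d\'eduisent}, Hermann, Paris, 1948.

\end{thebibliography}

\end{document}
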